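\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\J}{\Vert\mathcal{J}\Vert}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Twin correspondence for weak solutions]{Twin correspondence for weak solutions of minimal and maximal surface systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee's twin correspondence pairs smooth two dimensional minimal graphs in $\R^{n+2}$ having a positive area-angle with maximal graphs in $\R^{n+2}_n$. We extend it to weak solutions of class $W^{1,1}$ and prove that these are real analytic on both sides. Among area-non-increasing weak solutions, the only singular ones are special Lagrangian.

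We also remove the area-angle hypothesis. A weak solution of the minimal surface system is real analytic exactly when it forms, together with its twin, a continuous map whose graph has locally finite area and no boundary. In particular all $W^{1,2}$ weak solutions are real analytic. This was known for Lipschitz solutions, by a theorem of Hirsch, Mooney and Tione. The exponent $2$ is optimal, and we find the exact threshold in the Orlicz scale.
\end{abstract}

\maketitle

\tableofcontents

\section{Motivation and main results}

This paper determines what remains of the twin correspondence when its two hypotheses, smoothness and positivity of the area-angle, are dropped.

Calabi \cite{Cal} found a duality between minimal graphs in $\R^3$ and maximal graphs in Lorentz-Minkowski space. Lee \cite{Lee} extended it to every codimension. If $f:\Omega\subset\R^2\to\R^n$ is a $\mathcal C^2$ solution of the minimal surface system on a simply connected domain and
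\[
\J^2:=\sum_{i<j}\Big(\frac{\partial(f_i,f_j)}{\partial(x,y)}\Big)^2<1,
\]
then $f$ has a twin $g:\Omega\to\R^n$ whose graph is maximal in $\R^{n+2}_n$, and conversely. Later extensions \cite{LM,DLM} treat smooth graphs of codimension one in curved spaces.

The divergence form of the minimal surface system makes sense for every $f\in W^{1,1}_{\loc}$. For $n\ge2$ the area integrand is not convex, and the regularity of weak solutions is a delicate matter. Lawson and Osserman \cite[Conjecture 2.1]{LO} conjectured that Lipschitz weak solutions are also critical for inner variations. Hirsch, Mooney and Tione \cite{HMT} proved this in two variables, by showing that Lipschitz weak solutions are smooth. Tsai and Wang \cite{TW} proved it in all dimensions under a bound on the $2$-dilation, again for Lipschitz maps. Tione \cite{Ti} treated $W^{1,2}$ maps in two variables that are assumed to solve the inner variation equations as well. In \cite[Section 1]{HMT2}, where a right hand side is allowed, Hirsch, Mooney and Tione raise the problem of regularity for weak solutions that lie only in $W^{1,p}$.

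We solve this problem for the minimal surface system in two variables, for every $p\ge 1$ and every codimension. The twin is the main tool. Our results are as follows.

\smallskip
(A) Lee's correspondence holds between $W^{1,1}_{\loc}$ weak solutions with $\J<1$ almost everywhere and spacelike weak solutions of the maximal surface system. All of them are real analytic. More precisely, a weak solution with $\J\le1$ almost everywhere is either real analytic with $\J<1$ everywhere, or it is a special Lagrangian gradient map $\nabla h$ with $\det D^2h=1$ almost everywhere (Theorem \ref{twinA}).

\smallskip
(B) With no hypothesis on $\J$, a weak solution $f$ with twin $g$ is real analytic if and only if $(f,g)$ is continuous and its graph has locally finite area and no boundary. This is always so when $f\in W^{1,2}_{\loc}$ (Theorem \ref{crit}). The twin correspondence extends to a bijection defined on all minimal graphs with $\J\not\equiv1$ (Theorem \ref{twinB}).

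\smallskip
(C) These statements are optimal. For $n\ge2$, all weak solutions in $W^{1,p}_{\loc}$ are real analytic if and only if $p\ge2$. The exact Orlicz condition is $\int^\infty P(t)t^{-3}\,dt=\infty$ (Theorem \ref{orlicz}). Neither continuity nor the absence of boundary can be omitted in (B). In particular, there is a discontinuous entire weak solution whose graph in $\R^5$ has locally finite area and no boundary (Example \ref{torus}).

\smallskip
Section \ref{pre} contains the algebra of the twin relation and the results we quote. Section \ref{reg} proves the regularity criterion. Section \ref{twin} constructs the two versions of the correspondence, deduces a Bernstein-Calabi type theorem, and ends with the examples.

\section{Preliminaries}\label{pre}

\subsection{Notations and assumptions}
We fix $n\ge1$ and a simply connected domain $\Omega\subset\R^2=\C$, with coordinate $z=x+iy$. (The regularity statements are local, so they hold on any open set.) The unit disc is $\D$. Maps that agree almost everywhere are identified, and $|X|$ is the operator norm of a matrix $X$. For $X\in\R^{n\times2}$ with singular values $\lambda_1\ge\lambda_2\ge0$ we put
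\[
\J=\lambda_1\lambda_2,\qquad \gamma=I+X^TX,\qquad \omega=\sqrt{\det\gamma},\qquad A=\omega\gamma^{-1},\qquad \widehat\omega=\frac{1-\J^2}{\omega}.
\]
When $X=Df$, this $\J$ is the quantity of the introduction. The matrix $A$ is positive definite, $\det A=1$, and $\tr A\le2(1+|X|)$. We set
\[
Q=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\text{so that}\qquad AQA=Q .
\]
For $X,Z\in\R^{n\times2}$ we write $[X,Z]=\tr(XQZ^T)$ and $|Z|_A^2=\tr(ZAZ^T)$. Thus $[Df,Dg]\,dx\wedge dy=\sum_k df_k\wedge dg_k$. If $|Z|\le1$, we write $a(Z)=\sqrt{\det(I-Z^TZ)}$.

\subsection{Algebra of the twin relation}
If $I-Y^TY$ is positive or negative definite, we call $Y\in\R^{n\times2}$ \emph{definite}. We then let $\widehat A$ be the positive definite matrix of determinant one that is proportional to $(I-Y^TY)^{-1}$.

\begin{lemma}[\textbf{Twin matrices}]\label{alg}
Let $X\in\R^{n\times2}$ and $Y=XAQ$.\\
(a) The matrices $X$ and $Y$ have the same $2\times2$ minors, $|Y|\le|X|$, and
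\[
I-Y^TY=\frac{\widehat\omega}{\omega}\,\gamma .
\]
(b) The map $X\mapsto Y$ is a bijection from $\{\J\ne1\}$ onto the set of definite matrices. We have $\widehat A=A$, and the inverse map is $X=-Y\widehat AQ$.\\
(c) Whenever $|Z|\le1$,
\begin{equation}\label{dual}
[X,Z]+a(Z)\le\omega-\tfrac12|Z-Y|_A^2 .
\end{equation}
If $\J\le1$, then $|Y|\le1$ and $[X,Y]+a(Y)=\omega$.
\end{lemma}

\begin{proof}
(a) The minors agree because $\det(AQ)=1$. After a rotation of $\R^2$ we have $X^TX=\mathrm{diag}(\lambda_1^2,\lambda_2^2)$ and $A=\mathrm{diag}(\kappa^{-1},\kappa)$, where $\kappa^2=(1+\lambda_1^2)/(1+\lambda_2^2)$. Then $Y^TY=\mathrm{diag}(\kappa^2\lambda_2^2,\kappa^{-2}\lambda_1^2)$. Both entries are at most $\lambda_1^2$, and
\[
I-Y^TY=(1-\lambda_1^2\lambda_2^2)\,\mathrm{diag}\Big(\frac1{1+\lambda_2^2},\frac1{1+\lambda_1^2}\Big)=\frac{\widehat\omega}{\omega}\gamma .
\]

(b) If $\J\neq1$, then (a) shows that $Y$ is definite and $\widehat A=A$. Since $(AQ)^2=-I$, we recover $X=-Y\widehat AQ$. Conversely, let $Y$ be definite with singular values $\nu_1,\nu_2$, and define $X=-Y\widehat AQ$. The same diagonal computation gives
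\[
I+X^TX=\frac{1-\nu_1^2\nu_2^2}{\det(I-Y^TY)}\,(I-Y^TY).
\]
Hence $A=\widehat A$, $XAQ=Y$ and $\J=\nu_1\nu_2\ne1$.

(c) As $\det A=1$, the arithmetic-geometric mean inequality gives
\[
a(Z)\le\tfrac12\tr\big(A(I-Z^TZ)\big)=\tfrac12\tr A-\tfrac12|Z|_A^2 .
\]
We have $XQ=YA$, so $[X,Z]=\tr(YAZ^T)$. Also $|Y|_A^2=|X|_A^2=2\omega-\tr A$. Completing the square yields \eqref{dual}. If $\J\le1$, then $I-Y^TY=\widehat\omega A^{-1}\ge0$, so equality holds for $Z=Y$.
\end{proof}

Parts (a) and (b) extend the computations of \cite{Lee} to all values of $\J$. Inequality \eqref{dual} is a dual and quantitative counterpart, in two variables, of the calibration inequality of \cite{TW}.

\subsection{Weak solutions of the two systems}

\begin{definition}
A map $f\in W^{1,1}_{\loc}(\Omega,\R^n)$ is a \emph{weak solution of the minimal surface system} if each row of $Df\,A$ is divergence free in the sense of distributions, where $A=A(Df)$. Its \emph{twin} is the map $g\in W^{1,1}_{\loc}(\Omega,\R^n)$, unique up to an additive constant, such that
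\begin{equation}\label{rel}
Dg=Df\,AQ .
\end{equation}
\end{definition}

The field $Df\,A$ is locally integrable by Lemma \ref{alg}(a), and $g$ exists by the Poincar\'e Lemma. For smooth $f$, \eqref{rel} is Lee's twin relation.

\begin{definition}
A map $g\in W^{1,1}_{\loc}(\Omega,\R^n)$ is a \emph{weak solution of the maximal surface system} if $Dg$ is definite almost everywhere, and $Dg\,\widehat A$ is locally integrable and divergence free. It is \emph{spacelike} if $|Dg|<1$ almost everywhere.
\end{definition}

Given such a $g$, the field $-Dg\,\widehat AQ$ is a gradient $Df$. By Lemma \ref{alg}(b), $Df\,A=-Dg\,Q$, which is divergence free. This proves:

\begin{prop}\label{formal}
Up to additive constants, $f\mapsto g$ is a bijection from the weak solutions of the minimal surface system with $\J\ne1$ almost everywhere onto the weak solutions of the maximal surface system. We have $|Df|=|Dg\,\widehat A|$, and $g$ is spacelike exactly when $\J<1$ almost everywhere.
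\end{prop}

Now fix a weak solution $f$. Regarding $1$-forms as row vectors, we put $*\xi=\xi AQ$ and $\langle\xi,\xi'\rangle_A=\xi A\xi'^T$. We identify $2$-forms with functions. Then
\begin{equation}\label{star}
dg_k=*df_k,\quad \xi\wedge*\xi'=\langle\xi,\xi'\rangle_A,\quad |\xi\wedge\xi'|\le|\xi|_A|\xi'|_A,\quad |\xi|^2\le(\tr A)|\xi|_A^2,
\end{equation}
and $**=-1$. We often use that $\int du\wedge dv=0$ when one of $u,v$ is Lipschitz, the other is in $W^{1,1}$, and one of them has compact support.

The next lemma uses nothing about $A$ beyond \eqref{star} and $\tr A\in L^1_{\loc}$.

\begin{lemma}\label{cap}
Let $N\subset\Omega$ be open and connected. Let $V_1\le V_2\le\cdots$ be non-negative continuous functions in $W^{1,1}_{\loc}(N)$ with $\sup_j\int_K|dV_j|_A^2<\infty$ for each compact $K\subset N$. Then the set $Z=\{\sup_jV_j=\infty\}$ either has full measure in $N$ or is totally disconnected.
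\end{lemma}

\begin{proof}
By \eqref{star} and the Cauchy-Schwarz inequality, $dV_j$ is bounded in $L^1_{\loc}$. If $Z$ does not have full measure, the $V_j$ are uniformly bounded on a set of positive measure. By the Poincar\'e inequality they are then bounded in $W^{1,1}_{\loc}(N)$.

Take a closed square in $N$ with sides parallel to the axes. By Fubini's Theorem and Fatou's Lemma, on almost every horizontal or vertical segment across the square, a subsequence of $V_j$ is bounded in $W^{1,1}$, and hence uniformly bounded. These segments miss $Z$. So both coordinate projections of $Z$ are null sets, and every connected subset of $Z$ is a point.
\end{proof}

\subsection{Quoted results}
We use the following four theorems.

\smallskip\noindent
\textbf{Sto\"ilow} (see \cite{LP}). Let $w$ be a continuous open map from a plane domain to $\C$ with totally disconnected fibres. Then near each point $p$ we have $w=w(p)+\chi^\ell$, where $\ell\ge1$ is an integer and $\chi$ is a homeomorphism from a neighbourhood of $p$ onto a disc centred at $\chi(p)=0$.

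\smallskip\noindent
\textbf{Iwaniec-Kovalev-Onninen} \cite{IKO}. A homeomorphism $\psi$ between plane domains, of class $W^{1,2}_{\loc}$, is harmonic if its Hopf differential $\partial\psi\cdot\partial\overline\psi$ is holomorphic.

\smallskip\noindent
\textbf{Lewy} \cite{Lew}. A harmonic homeomorphism between plane domains has nowhere vanishing Jacobian.

\smallskip\noindent
\textbf{Li} \cite[Theorem 1.1]{Li}, in a special case. Let $B$ be a disc, and let $g_0:\overline B\to\R^n$ be smooth with $|Dg_0|<1$ on $\overline B$. There is a smooth solution $G:\overline B\to\R^n$ of the maximal surface system with $|DG|<1$ on $\overline B$ and $G=g_0$ on $\partial B$. It satisfies $\int_Ba(DG)\ge\int_Ba(Dg_0)$.

\section{Two dimensional weak minimal graphs in $\R^{n+2}$}\label{reg}

\subsection{A criterion for regularity}
Let $f$ be a weak solution with twin $g$, and put $U=(x,y,f,g):\Omega\to\R^{2n+2}$.

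\begin{definition}
The graph of $(f,g)$ is \emph{closed} if all $2\times2$ minors of $DU$ are locally integrable and
\begin{equation}\label{closed}
\int_\Omega d(\varphi\circ U)\wedge dv=0
\end{equation}
for every component $v$ of $U$ and every $\varphi\in\mathcal C^1_c(\Omega\times\R^{2n})$.
\end{definition}

This says that the graph has locally finite area and has no boundary as a current in $\Omega\times\R^{2n}$; see \cite{GMS}.

\begin{theorem}[\textbf{Regularity criterion}]\label{crit}
For a weak solution $f\in W^{1,1}_{\loc}(\Omega,\R^n)$ of the minimal surface system with twin $g$, the following are equivalent.\\
(a) The maps $f$ and $g$ are real analytic.\\
(b) For every disc $B\Subset\Omega$,
\begin{equation}\label{tail}
\liminf_{t\to\infty}\ t\int_{B\cap\{|Df|>t\}}|Df|=0 .
\end{equation}
(c) The map $(f,g)$ is continuous and its graph is closed.\\
In particular, every weak solution of class $W^{1,2}_{\loc}$ is real analytic.
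\end{theorem}

Clearly (a) implies (b). The last sentence follows because the expression in \eqref{tail} is at most $\int_{B\cap\{|Df|>t\}}|Df|^2$.

\begin{remark}
The proof borrows several devices from the theory of mappings of finite distortion. These are Lipschitz truncation and weak monotonicity below the natural exponent \cite{IKO2,KKMOZ}, the double logarithm \cite{VM}, Sto\"ilow factorization under integrable distortion \cite{IS}, and the $W^{1,2}$ regularity of the inverse \cite{HK}. We prove the forms we need. For Lipschitz solutions, the harmonicity of $f$ in isothermal coordinates is used in \cite{HMT}, and the Hopf differential of the coordinate change is used in \cite{HMT2}. Our metric is not uniformly elliptic, so we do not solve a Beltrami equation. We obtain the isothermal coordinate from the twin.
\end{remark}

\subsection{From integrability to closed graphs}

\begin{proof}[Proof that (b) implies (c)]
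Put $m=|DU|$, so that $1\le m\le C(1+|Df|)$, and fix a disc $B\Subset\Omega$. By \eqref{tail} there are $t_j\uparrow\infty$ with
\begin{equation}\label{tailm}
t_j\int_{B\cap\{m>t_j/2\}}m\longrightarrow0 .
\end{equation}
Let $E_j$ be the set where the Hardy-Littlewood maximal function of $m\mathbf 1_B$ exceeds $t_j$. These sets decrease, and $|E_j|\le Ct_j^{-1}\int_{B\cap\{m>t_j/2\}}m$.

\textbf{Step A.} Let $u\in W^{1,1}$ have compact support in $B$ and satisfy $|du|\le Cm$. Let $v$ be a component of $U$. We claim that
\begin{equation}\label{trunc}
\lim_{j\to\infty}\int_{B\setminus E_j}du\wedge dv=0 .
\end{equation}
Outside $E_j$ and a null set, $u$ is $Ct_j$-Lipschitz. Extend it with the same constant, and multiply by a fixed cutoff in $\mathcal C^1_c(B)$ that equals $1$ on the support of $u$. For large $j$ this gives a $C't_j$-Lipschitz function $u_j$, compactly supported in $B$ and equal to $u$ almost everywhere off $E_j$. Since $\int du_j\wedge dv=0$,
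\[
\Big|\int_{B\setminus E_j}du\wedge dv\Big|\le C't_j\int_{B\cap E_j}m\le C't_j\Big(\int_{B\cap\{m>t_j/2\}}m+\frac{t_j}2|E_j|\Big).
\]
The right side tends to zero by \eqref{tailm}.

\textbf{Step B.} (Continuity.) Let $p\in B$. For almost every small $r$, the trace of $f_k$ on $\partial B_r(p)$ is absolutely continuous. Let $M$ be its maximum, and take $u=(f_k-M)_+\mathbf 1_{B_r(p)}$ and $v=g_k$ in \eqref{trunc}. Here $du\wedge dv=|du|_A^2\ge0$, so monotone convergence gives $u=0$. The same argument applies to $-f_k$ and, since $df_k=-*dg_k$, to $\pm g_k$. So for $v=f_k$ or $v=g_k$,
\[
\operatorname*{ess\,osc}_{B_r(p)}v\le\int_{\partial B_r(p)}m\qquad\text{for almost every small } r.
\]
Suppose that the left side is at least $\delta>0$ for all $r$. Then for all large $t$,
\[
\int_{B\cap\{m>t\}}m\ \ge\ \int_0^{\delta/(4\pi t)}(\delta-2\pi rt)\,dr\ \ge\ \frac{\delta^2}{8\pi t},
\]
which contradicts \eqref{tailm}. Thus the essential oscillation tends to zero at every point, and $(f,g)$ is continuous.

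\textbf{Step C.} (Closedness.) Take $u=\eta f_k$ and $v=g_k$ in \eqref{trunc}, where $0\le\eta\in\mathcal C_c^1(B)$. Monotone convergence gives
\[
\int\eta\,|df_k|_A^2=-\int f_k\,d\eta\wedge dg_k<\infty .
\]
Also $|dg_k|_A=|df_k|_A$ and $|dx|_A^2+|dy|_A^2=\tr A$. By \eqref{star}, all minors of $DU$ are locally integrable. Now \eqref{trunc} with $u=\varphi\circ U$ gives \eqref{closed} by dominated convergence, when $\varphi$ is supported in $B\times\R^{2n}$. A partition of unity finishes the proof.
\end{proof}

\subsection{Isothermal coordinates from the twin}

\begin{proof}[Proof that (c) implies (a)]
We may assume that some $w=f_k+ig_k$ is not constant. Its Jacobian is
\[
\mu:=df_k\wedge dg_k=|df_k|_A^2=|dg_k|_A^2\in L^1_{\loc},
\]
and $\langle df_k,dg_k\rangle_A=0$. Since $U$ is continuous, \eqref{closed} holds for $\varphi=\eta(x,y)\Phi(f,g)$ with any $\eta\in\mathcal C^1_c(\Omega)$ and $\Phi\in\mathcal C^1$. In particular, for every smooth $1$-form $\alpha$ on $\C$,
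\begin{equation}\label{stokes}
\int\eta\,w^*d\alpha=-\int d\eta\wedge w^*\alpha .
\end{equation}

\textbf{Step A.} (The fibres of $w$ are totally disconnected.) Fix $w_0\in\C$ and a domain $N\Subset\Omega$ on which $w$ is not constant. Choose $R\ge1+\sup_N|w-w_0|^2$. For $0<\varepsilon\le1$ the function
\[
\Phi_\varepsilon(\zeta)=1+\log\frac{R}{|\zeta-w_0|^2+\varepsilon}
\]
is smooth and superharmonic, and it is at least $1$ on $w(\overline N)$. So $\Delta\log\Phi_\varepsilon\le-|\nabla\log\Phi_\varepsilon|^2$ there.

Put $V_\varepsilon=\log\Phi_\varepsilon(w)$, and let $\alpha$ be the Euclidean Hodge dual of $d\log\Phi_\varepsilon$ near $w(\overline N)$. Then $w^*\alpha=*dV_\varepsilon$ and $w^*d\alpha\le-|dV_\varepsilon|_A^2$. For $\eta\in\mathcal C_c^1(N)$, formula \eqref{stokes} with $\eta^2$ in place of $\eta$ gives
\[
\int\eta^2|dV_\varepsilon|_A^2\le2\int|\eta|\,|d\eta|_A|dV_\varepsilon|_A,\qquad\text{so}\qquad\int\eta^2|dV_\varepsilon|_A^2\le4\int|d\eta|_A^2 .
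\]
As $\varepsilon\downarrow0$, the functions $V_\varepsilon$ increase, and they tend to infinity exactly on $N\cap w^{-1}(w_0)$. This is a proper relatively closed subset of $N$, so it does not have full measure. By Lemma \ref{cap} it is totally disconnected. We now let $N$ exhaust $\Omega$.

\textbf{Step B.} (The map $w$ is open.) Let $N\Subset\Omega$ be open. Let $\rho$ be a smooth function with compact support in a component of $\C\setminus w(\partial N)$, and let $\deg$ be the degree of $w|_N$ over that component. Then
\begin{equation}\label{deg}
\int_N\rho(w)\,\mu=\deg\cdot\int_\C\rho .
\end{equation}
To see this, choose $\alpha$ with $d\alpha=\rho$, and choose $\eta\in\mathcal C^1_c(N)$ equal to $1$ near $N\cap w^{-1}(\operatorname{spt}\rho)$. By \eqref{stokes}, the left side of \eqref{deg} equals $-\int d\eta\wedge w^*\alpha$. This expression is continuous under convergence that is both uniform and in $W^{1,1}$. For sufficiently fine mollifications of $w$ it equals the right side of \eqref{deg}.

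By Step A, each point $p$ has arbitrarily small neighbourhoods $N$ with $w(p)\notin w(\partial N)$. Moreover $w$ is not constant near $p$, so $\mu$ does not vanish almost everywhere near $p$. Take $\rho\ge0$ with $\rho(w(p))>0$ in \eqref{deg}. We find that the degree over $w(p)$ is positive, so $w(N)$ is a neighbourhood of $w(p)$. Thus $w$ is open, and Sto\"ilow's Theorem applies.

\textbf{Step C.} (Points where $w$ is locally injective.) Suppose that $w$ is injective on the closure of a disc $N\Subset\Omega$. Let $\psi:w(N)\to N$ be its inverse. The degree is $1$, so by \eqref{deg} the map $w$ pushes the measure $\mu\,dxdy$ on $N$ forward to Lebesgue measure on $w(N)$. In particular $\mu\circ\psi>0$ almost everywhere.

Let $v$ be a component of $U$ and let $\varphi\in\mathcal C_c^\infty(w(N))$. Apply \eqref{closed} to the function $v\,\varphi(w)$, which has compact support in $N$, and to the component $g_k$. We obtain
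\[
\int_{w(N)}(v\circ\psi)\,\partial_1\varphi=\int_Nv\,d(\varphi(w))\wedge dg_k=-\int_N\varphi(w)\,dv\wedge dg_k=-\int_{w(N)}\varphi\,\Big(\frac{dv\wedge dg_k}{\mu}\Big)\circ\psi .
\]
The last equality uses that $dg_k=0$ where $\mu=0$. The derivative $\partial_2$ is treated in the same way, with $f_k$ in place of $g_k$. We conclude that
\[
d(v\circ\psi)=\big(dv\,(Dw)^{-1}\big)\circ\psi,\qquad \int_{w(N)}|d(v\circ\psi)|^2\le\int_N|dv|_A^2<\infty .
\]
The last integral is finite because $|df_l|_A^2=|dg_l|^2_A$ is a minor of $DU$ and $\tr A\in L^1_{\loc}$. So $U\circ\psi\in W^{1,2}$, and the chain rule holds.

Where $\mu>0$ we have $Dw\,A\,Dw^T=\mu I$, so $Dw^TDw$ is proportional to $\gamma$. Hence $(\psi,f\circ\psi)$ is conformal almost everywhere. Moreover, the relation $dg_l=*df_l$ becomes the Cauchy-Riemann system for $F_l=(f_l+ig_l)\circ\psi$. By Weyl's Lemma each $F_l$ is holomorphic. Conformality now reads
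\[
\partial\psi\cdot\partial\overline\psi=-\frac14\sum_{l=1}^n(F_l')^2 .
\]
By the theorem of Iwaniec, Kovalev and Onninen, $\psi$ is harmonic. So all components of $U\circ\psi$ are harmonic.

\textbf{Step D.} Let $p\in\Omega$ be arbitrary, and write $w=w(p)+\chi^\ell$ near $p$. Away from $0$, the map $\chi^{-1}$ is locally the composition of a holomorphic map and a local inverse of $w$. By Step C, $U\circ\chi^{-1}$ is harmonic on a punctured disc. It is continuous, so it is harmonic on the whole disc. Its first two components form the homeomorphism $\chi^{-1}$, which is a real analytic diffeomorphism by Lewy's Theorem. Therefore $U=(U\circ\chi^{-1})\circ\chi$ is real analytic near $p$.
\end{proof}

\section{Twin correspondence and its applications}\label{twin}

\subsection{Twin correspondence in $W^{1,1}$}
In the area-angle range of \cite{Lee}, no integrability is needed beyond what gives the equations a meaning.

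\begin{theorem}[\textbf{Twin correspondence for weak solutions}]\label{twinA}
Let $f\in W^{1,1}_{\loc}(\Omega,\R^n)$ be a weak solution of the minimal surface system with $\J\le1$ almost everywhere, and let $g$ be its twin. Exactly one of the following holds.\\
(a) The maps $f$ and $g$ are real analytic, $\J<1$ everywhere, and the graph of $g$ is a spacelike maximal surface in $\R^{n+2}_n$.\\
(b) We have $\J=1$ almost everywhere, $g$ is affine, and $f=L\nabla h+c$. Here $L:\R^2\to\R^n$ is a linear isometric embedding, $c\in\R^n$, and $h\in W^{2,1}_{\loc}(\Omega)$ is locally convex with $\det D^2h=1$ almost everywhere.

Conversely, every map $L\nabla h+c$ as in (b) is a weak solution. Every spacelike weak solution of the maximal surface system is the twin of a map as in (a), unique up to an additive constant.
\end{theorem}

\begin{proof}
By Lemma \ref{alg} we have $|Dg|\le1$, so $g$ is $1$-Lipschitz on every disc in $\Omega$. Also $\omega\in L^1_{\loc}$.

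\smallskip
\textbf{Claim A.} \emph{If $B\Subset\Omega$ is a disc and $\J<1$ on a subset of $B$ of positive measure, then (a) holds on $B$.}

We translate and rescale so that $B$ is the unit disc.

\textbf{Step A1.} (Approximation by maximal graphs.) Let $g^j$ be $(1-1/j)$ times a mollification of $g$. We arrange that $g^j\to g$ uniformly on $\overline B$ and that $Dg^j\to Dg$ almost everywhere. Let $G^j$ be the maximal graph with $G^j=g^j$ on $\partial B$ given by Li's Theorem. Then
\[
\int_B[Df,DG^j]=\int_B[Df,Dg^j],\qquad\int_Ba(DG^j)\ge\int_Ba(Dg^j).
\]
So \eqref{dual} gives
\[
\frac12\int_B|DG^j-Dg|_A^2\le\int_B\big(\omega-[Df,Dg^j]-a(Dg^j)\big).
\]
By dominated convergence and Lemma \ref{alg}(c), the right side tends to zero. Passing to a subsequence, $DG^j\to Dg$ almost everywhere. The maps $G^j$ are $1$-Lipschitz, so also $G^j\to g$ uniformly. By hypothesis we can fix a point $p\in B$ at which $DG^j(p)$ converges to a matrix of norm less than $1$.

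\textbf{Step A2.} (A limit of conformal parameters.) The metric induced by $G^j$ is smooth and positive definite on $\overline B$. So there is an orientation preserving homeomorphism $\psi_j:\overline\D\to\overline B$, conformal in $\D$ for this metric, with $\psi_j(0)=p$. The map $X_j=(\psi_j,G^j\circ\psi_j):\D\to\R^{n+2}_n$ is conformal and harmonic.

Write $\psi_j(e^{is})=e^{i\theta_j(s)}$, where $\theta_j$ is increasing, $\theta_j(0)\in[0,2\pi)$ and $\theta_j(s+2\pi)=\theta_j(s)+2\pi$. By Helly's Theorem, a subsequence of $\theta_j$ converges pointwise to a non-decreasing function $\theta$. Then $\psi_j$ converges locally uniformly to the Poisson integral $\psi$ of $e^{i\theta}$. The harmonic maps $X_j$ converge, with all derivatives, to $X=(\psi,g\circ\psi)$. Since $|\psi(0)|<1=|e^{i\theta}|$, the map $\psi$ is not constant.

The functions $\partial\psi_j$ and $\partial\overline\psi_j$ are holomorphic, and $|\partial\overline\psi_j|<|\partial\psi_j|$. By Hurwitz's Theorem, $\partial\psi$ has no zeros. The holomorphic function $\partial\overline\psi/\partial\psi$ has modulus at most $1$. Its modulus at $0$ is less than $1$, because the metrics induced by $G^j$ at $p$ converge to a positive definite one. By the maximum principle, its modulus is less than $1$ everywhere.

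Thus $\psi$ is a local diffeomorphism. Being a limit of injective maps, it is a diffeomorphism onto an open set $N\subset B$. It follows that $g$ is real analytic on $N$ and that $DG^j\circ\psi_j\to Dg\circ\psi$. In particular $|Dg(p)|<1$.

\textbf{Step A3.} (The limit is spacelike.) Suppose that $|Dg(q)\xi|=|\xi|=1$ for some $q\in N$ and $\xi\in\R^2$. Then $\nu=(\xi,Dg(q)\xi)$ is a null vector of $\R^{n+2}_n$. It lies in the tangent plane at $q$, on which the metric is positive semi-definite, so it is orthogonal to that plane. Hence the holomorphic function $\langle\partial X,\nu\rangle$ vanishes at $\psi^{-1}(q)$.

On the other hand, the orthogonal complement of a spacelike $2$-plane in $\R^{n+2}_n$ is negative definite. So the holomorphic functions $\langle\partial X_j,\nu\rangle$ have no zeros, and $\langle\partial X,\nu\rangle$ does not vanish at $0$. This contradicts Hurwitz's Theorem.

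Therefore $|Dg|<1$ on $N$. By Lemma \ref{alg}, on $N$ we have $A=\widehat A$, the map $Df=-Dg\,\widehat AQ$ is real analytic, and $\J<1$.

\textbf{Step A4.} (We have $N=B$.) By conformal invariance, the Dirichlet energy of $\psi$ equals
\[
\int_N\big(|dx|_A^2+|dy|_A^2\big)=\int_N\tr A\le2\int_B(1+|Df|)<\infty .
\]
By Douglas' formula, this energy is a constant multiple of
\[
\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{|e^{i\theta(s)}-e^{i\theta(t)}|^2}{|e^{is}-e^{it}|^2}\,ds\,dt .
\]
The integral diverges if $\theta$ has a jump of size in $(0,2\pi)$. A jump of size $2\pi$ would make $\psi$ constant. So $\theta$ is continuous. Then $\psi$ extends continuously to $\overline\D$ and maps $\partial\D$ to $\partial B$ with degree one. Hence $N=B$, and Claim A is proved.

\smallskip
By Claim A, every point has a neighbourhood on which either (a) holds or $\J=1$ almost everywhere. Since $\Omega$ is connected, one of these alternatives holds on all of $\Omega$.

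\smallskip
\textbf{Claim B.} \emph{If $\J=1$ almost everywhere, then (b) holds.}

Put $S=(Df^TDf)^{1/2}$. The formulas in the proof of Lemma \ref{alg} give
\[
Dg^TDg=I,\qquad A=S^{-1}=\adj S,\qquad[Df,Dg]=\omega=\tr S .
\]

\textbf{Step B1.} (The matrix $A$ is divergence free.) Let $\sigma(X)=\lambda_1+\lambda_2$ be the trace norm. Then $\sigma(X)\ge[X,Dg]$ for every $X$, with equality for $X=Df$. Given $W\in\mathcal C_c^\infty(\Omega,\R^2)$, put $f^t=f\circ(\mathrm{id}+tW)^{-1}$. Since $f^t-f$ has compact support,
\[
\int\big(\sigma(Df^t)-\sigma(Df)\big)\ge\int[Df^t-Df,Dg]=0 .
\]
After a change of variables, the left side equals $\int\big(\sigma(Df(I+t\adj DW))-\sigma(Df)\big)$. The norm $\sigma$ is Lipschitz, and it is differentiable at matrices of rank two. So we may differentiate under the integral at $t=0$, and we find
\[
0=\int\tr(S\adj DW)=\int\tr(A\,DW).
\]

\textbf{Step B2.} (The twin is affine.) By Step B1 and the relation $*dg_k=-df_k$, each of the functions $v=x,y,g_1,\dots,g_n$ satisfies $\int\langle dv,d\eta\rangle_A=0$ for all compactly supported Lipschitz $\eta$. These functions are locally Lipschitz. Testing with $(v-c)\eta$, for a constant $c$, gives
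\[
\int\langle d((v-c)^2),d\eta\rangle_A=-2\int\eta\,|dv|_A^2 .
\]
Fix a disc $B\Subset\Omega$ and a point $p\in B$, and consider on $B$ the function
\[
u(z)=|z-p|^2-|g(z)-g(p)|^2\ge0 .
\]
Since $\sum_k|dg_k|_A^2=\tr A=|dx|_A^2+|dy|_A^2$, we obtain
\begin{equation}\label{ueq}
\int\langle du,d\eta\rangle_A=0
\end{equation}
for all Lipschitz $\eta$ with compact support in $B$.

Suppose that $u\ge c>0$ on the boundary of a small disc $B'$ centred at $p$. Then \eqref{ueq} with $\eta=(c-u)_+\mathbf 1_{B'}$ gives $u\ge c$ on $B'$, which is false at $p$. So $u$ has a zero $q\neq p$. As $g$ is $1$-Lipschitz, $u$ vanishes on the whole segment from $p$ to $q$.

Now put $V_\varepsilon=\log\big((1+\sup_B u)/(u+\varepsilon)\big)$ for $0<\varepsilon\le1$. Testing \eqref{ueq} with $\eta^2/(u+\varepsilon)$ gives $\int\eta^2|dV_\varepsilon|_A^2\le4\int|d\eta|_A^2$. The zero set of $u$ contains a segment, so by Lemma \ref{cap} it has full measure. Thus $u\equiv0$. Since $p$ was arbitrary, $g$ preserves distances on $B$, and so it is affine there. Hence $Dg$ is constant on $\Omega$.

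\textbf{Step B3.} The constant matrix $L=-Dg\,Q$ satisfies $L^TL=I$, and
\[
Df=-Dg\,AQ=-Dg\,QA^{-1}=LS .
\]
So $D(L^Tf)=S$ is symmetric and positive definite with determinant one. Therefore $L^Tf=\nabla h$ and $f=L\nabla h+c$, as in (b). Claim B is proved.

\smallskip
For the converse, if $f=L\nabla h+c$ as in (b), then $A=(D^2h)^{-1}$. So $Df\,A=L$ is constant and $f$ is a weak solution. The last assertion of the theorem follows from Proposition \ref{formal} and the dichotomy just proved.
\end{proof}

\begin{corollary}[\textbf{Bernstein-Calabi type theorem for weak solutions}]
Every entire spacelike weak solution of the maximal surface system is affine. So is every entire weak solution of the minimal surface system with $\J\le1$ almost everywhere and $\J<1$ on a set of positive measure.
\end{corollary}

\begin{proof}
In both cases Theorem \ref{twinA} gives a smooth entire maximal graph with positive area-angle. Such a graph is a plane, by \cite{Cal} for $n=1$ and \cite[Section 4.1]{Lee} for $n\ge2$. Its twin is then also a plane.
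\end{proof}

\subsection{Twin correspondence without the area-angle condition}

\begin{theorem}[\textbf{Twin correspondence for all Jacobians}]\label{twinB}
Up to additive constants, the relation \eqref{rel} is a bijection between the following two classes:\\
(a) weak solutions $f\in W^{1,2}_{\loc}(\Omega,\R^n)$ of the minimal surface system for which $\J$ is not equal to $1$ almost everywhere;\\
(b) weak solutions $g$ of the maximal surface system with $Dg\,\widehat A\in L^2_{\loc}$.\\
Here the hypothesis on $\J$ in (a) means that $\{\J\neq1\}$ has positive measure. All these maps are real analytic. The classes do not change if square integrability is replaced by the weaker condition \eqref{tail}, imposed on $Df$ and on $Dg\,\widehat A$ respectively. At every point the metrics $ds^2$ and $d\widehat s^{\,2}$ induced on the two graphs satisfy
\[
d\widehat s^{\,2}=\frac{\widehat\omega}{\omega}\,ds^2,\qquad\omega\widehat\omega=1-\J^2,\qquad\text{and}\qquad\frac{\partial(f_i,f_j)}{\partial(x,y)}=\frac{\partial(g_i,g_j)}{\partial(x,y)} .
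\]
\end{theorem}

\begin{proof}
Let $f$ be a weak solution that satisfies \eqref{tail}, with $\{\J\ne1\}$ of positive measure. By Theorem \ref{crit}, $f$ and its twin are real analytic. So $\{\J=1\}$ is a null set, and Proposition \ref{formal} shows that the twin belongs to (b).

Conversely, let $g$ be a weak solution of the maximal surface system such that $Dg\,\widehat A$ satisfies \eqref{tail}. By Proposition \ref{formal}, $g$ is the twin of a weak solution $f$ that satisfies \eqref{tail} and has $\J\ne1$ almost everywhere. This $f$ is unique up to a constant, and it is real analytic by Theorem \ref{crit}. The identities are those of Lemma \ref{alg}(a).
\end{proof}

\begin{remark}
The twin graph is spacelike where $\J<1$, negative definite where $\J>1$, and totally null where $\J=1$. The case $\J\equiv1$ must be excluded. By Theorem \ref{twinA}(b) the twin is then a totally null plane, and it does not determine $h$.
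\end{remark}

\subsection{Optimality of the hypotheses}

\begin{example}[\textbf{The Lagrangian catenoid}]\label{cat}
Let $f(z)=\sqrt{1+|z|^2}\,z/|z|$, the map of \cite[Example 2]{Lee} with $\rho=1$. It is the gradient of a convex function $h\in W^{2,1}_{\loc}(\R^2)$ with $\det D^2h=1$ away from the origin. By Theorem \ref{twinA}, it is a weak solution on the whole plane, with $\J\equiv1$. It is discontinuous at the origin, and $|Df|=\sqrt{1+|z|^2}/|z|$. So the alternative (b) in Theorem \ref{twinA} contains singular maps, and the lower limit in \eqref{tail} cannot be allowed to be positive and finite.
\end{example}

\begin{theorem}[\textbf{The exact integrability threshold}]\label{orlicz}
Let $n\ge2$, and let $P:[0,\infty)\to[0,\infty)$ be such that $P(t)/t$ is non-decreasing for $t>0$. The following are equivalent.\\
(a) Every weak solution of the minimal surface system with $P(|Df|)\in L^1_{\loc}$ is real analytic.\\
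(b) We have $\int_1^\infty P(t)\,t^{-3}\,dt=\infty$.\\
In particular, for $1\le p<\infty$, all weak solutions in $W^{1,p}_{\loc}$ are real analytic if and only if $p\ge2$.
\end{theorem}

\begin{proof}
Assume (b), and let $f$ be a weak solution that is not real analytic. By Theorem \ref{crit} there are a disc $B\Subset\Omega$ and $c,t_0>0$ such that the measure $|Df|\,dxdy$ gives $B\cap\{|Df|>t\}$ mass at least $c/t=c\int_t^\infty s^{-2}ds$, for all $t\ge t_0$. Since $P(t)/t$ is non-decreasing, the layer cake formula gives
\[
\int_BP(|Df|)=\int_B\frac{P(|Df|)}{|Df|}\,|Df|\ \ge\ c\int_{t_0}^\infty\frac{P(s)}{s}\,\frac{ds}{s^2}=\infty .
\]
(The set where $Df=0$ is omitted from the first two integrals.) This proves (a).

If (b) fails, take $f$ from Example \ref{cat}, composed with an isometric embedding $\R^2\to\R^n$ and translated so that its singular point lies in $\Omega$. The substitution $t=\sqrt{1+r^2}/r$ shows that the integral of $P(|Df|)$ over the unit disc about that point is $2\pi\int_{\sqrt2}^\infty P(t)\,t\,(t^2-1)^{-2}dt<\infty$.
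\end{proof}

The same integral condition governs mappings of finite distortion \cite{KKMOZ}. We now show that both halves of condition (c) in Theorem \ref{crit} are needed.

\begin{example}[\textbf{A continuous singular solution}]\label{cont}
We iterate the catenoid. For related constructions with $\det D^2h=0$, see \cite{LiuM}.

Put $c_k=1+4^k$, $D_0=\D$ and $f^0(z)=\sqrt2\,z$. Suppose that $f^k$ is Lipschitz on $\overline\D$, and that $Df^k=\sqrt{c_k}\,I$ on an open set $D_k$ of area $4^{-k}\pi$. Cover $D_k$, up to a null set, by disjoint discs $B_R(p)\subset D_k$ with $R\le4^{-k}$. In each of them, with $r=|z-p|$, replace $f^k$ by
\[
f^{k+1}(z)=f^k(p)+
\begin{cases}
\sqrt{r^2+(c_k-1)R^2}\ \dfrac{z-p}{r}, & R/2\le r\le R,\\[6pt]
\sqrt{c_{k+1}}\,(z-p), & r\le R/2 .
\end{cases}
\]
The pieces match because $c_{k+1}=4c_k-3$. Let $D_{k+1}$ be the union of the inner discs. On the annuli, $Df^{k+1}$ is symmetric and positive definite with determinant one. Moreover $|Df^{k+1}|\le\sqrt{c_{k+1}}$ on $D_k$. Therefore
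\[
\sup|f^{k+1}-f^k|\le C2^{-k},\qquad\int_\D|Df^{k+1}-Df^k|\le C2^{-k}.
\]
The limit $f$ is continuous on $\overline\D$, lies in $W^{1,1}$, and has the form in Theorem \ref{twinA}(b). So it is a weak solution with an affine twin, and its graph has finite area.

Since $f=\sqrt2\,z$ on $\partial\D$, the image $f(\D)$ has area at least $2\pi$. But $\int_\D\det Df=\pi$. By the area formula, $f$ is not of class $\mathcal C^1$.
\end{example}

In Example \ref{cat} the graph has a hole, bounded by a circle over the origin. One might hope that holes are the only source of singularities. The next example disproves this. Over the origin we place a commutator of two loops, which vanishes as a current. Such curves occur in examples of Cartesian maps in \cite{GMS}. Here the curve has to bound an exact minimal graph.

\begin{example}[\textbf{A discontinuous solution with closed graph}]\label{torus}
Let $\wp$ be the Weierstrass function of the lattice $\mathbb Z+i\mathbb Z$, and put $e=\wp(1/2)$. Then
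\[
\wp'^{\,2}=4\wp(\wp^2-e^2),\qquad\wp''=6\wp^2-2e^2 .
\]
Both $\wp$ and $\wp'$ vanish at the corners of the square $\Pi=(-\frac12,\frac12)^2$.

Let $\zeta:\Pi\to\D$ be the Riemann map with $\zeta(0)=0$ and $\zeta'(0)>0$. By reflection, $\zeta$ extends holomorphically to a neighbourhood of $\overline\Pi$. The zeros of $\zeta'$ on $\overline\Pi$ are the corners, and they are simple. The function $(\zeta'/\zeta)^2$ is even, has principal part $\tau^{-2}$ at $\tau=0$, and is real on $\partial\Pi$ and on the axes. So it extends to an elliptic function that differs from $\wp$ by a constant. It vanishes at the corners, and therefore $(\zeta'/\zeta)^2=\wp$.

The harmonic map
\[
\psi=\tfrac12\big(1/\zeta-\overline\zeta\,\big)
\]
is an orientation preserving diffeomorphism from $\Pi\setminus\{0\}$ onto $\C\setminus\{0\}$. It vanishes on $\partial\Pi$ and satisfies $\partial\psi\cdot\partial\overline\psi=\wp/4$.

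Next we construct the height functions. For a polynomial $q$, we have $(q(\wp)\wp')'=b(\wp)$, where
\[
b(s)=4s(s^2-e^2)\,q'(s)+(6s^2-2e^2)\,q(s).
\]
By interpolation, choose $q$ with complex coefficients so that $b(s)^2=-s$ for $s=0,\pm e$. Then $b(s)^2+s=4s(s^2-e^2)\,r(s)$ for some polynomial $r$. Let $F_3=q(\wp)\wp'$, and let $F_1,F_2$ be polynomials in $\wp$ with
\[
F_1'=\tfrac12\big(1-r(\wp)\big)\wp',\qquad F_2'=\tfrac i2\big(1+r(\wp)\big)\wp' .
\]
Then $F=(F_1,F_2,F_3)$ is elliptic, with poles only at lattice points. Its derivative vanishes at the corners of $\Pi$, and
\[
F_1'^{\,2}+F_2'^{\,2}+F_3'^{\,2}=-r(\wp)\wp'^{\,2}+b(\wp)^2=-\wp .
\]
Hence $(\psi,\operatorname{Re}F)$ is conformal and harmonic. Define $f,g:\C\setminus\{0\}\to\R^3$ by
\[
f+ig=F\circ\psi^{-1}.
\]
Then $f$ is a minimal graph in $\R^5$, and \eqref{rel} holds away from the origin.

Near $\partial\Pi$, both $F$ and $dF/d\zeta=F'/\zeta'$ are bounded. As a function of $\zeta$, the map $\psi$ has least singular value $\frac12(|\zeta|^{-2}-1)=|\psi|/|\zeta|$. So $f$ and $g$ are bounded near $z=0$, and $|Df|+|Dg|\le C/|z|$ there. Thus they belong to $W^{1,p}_{\loc}(\R^2)$ for all $p<2$. By \eqref{rel}, $f$ is an entire weak solution with twin $g$.

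The map $\widetilde U=U\circ\psi=(\psi,F)$ is smooth up to $\partial\Pi$, so the minors of $DU$ are locally integrable. By Stokes' Theorem, the integral in \eqref{closed} equals
\[
\oint_{\partial\Pi}\varphi(\widetilde U)\,d(v\circ\psi).
\]
On $\partial\Pi$ we have $\widetilde U=(0,F)$, and $F$ is doubly periodic. So opposite sides cancel, and the graph of $(f,g)$ is closed. In the same way, the graph of $f$ has locally finite area and no boundary.

Finally, on the open sides of $\Pi$ the normal derivative of $\psi$ does not vanish, while its tangential derivative does. By conformality, $\operatorname{Re}F$ is not constant on $\partial\Pi$. Hence $f$ is discontinuous at the origin.
\end{example}

\begin{remark}
Condition (c) of Theorem \ref{crit} involves the twin. Examples \ref{cont} and \ref{torus} show that neither continuity of $f$ nor closedness of its graph is enough by itself. We have not decided whether these two conditions together, imposed on $f$ alone, imply regularity. We also do not treat the systems with a right hand side studied in \cite{HMT2}, or graphs of dimension greater than two.
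\end{remark}

\end{document}
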